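# Simple closed curves and bounded representations of surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be a semisimple representation of rank $r$ of a surface group of genus $g$, over $\mathbb C$ or over an ultrametric field. We show that, if $g$ is large in terms of $r$ and the eigenvalues of simple closed curves are bounded, then $\rho$ is bounded. In particular, the relatively compact mapping class group orbits in the complex character variety are exactly those of unitary representations. This was known in rank two. For $g\ge 32r^2$ we show that a semisimple complex representation of finite order on simple closed curves has finite image. The Grothendieck–Katz $p$-curvature conjecture follows in rank $r$ for generic curves of genus at least $32r^2$.

## 1. Introduction

**Representations and simple closed curves.** Let $\Sigma$ be a compact connected oriented surface of genus $g$, with any number of boundary components, and let $\pi=\pi_1(\Sigma)$. Let $\mathcal S\subset\pi$ be the set of elements freely homotopic to a nonseparating simple closed curve.

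A *valued field* will mean either $\mathbb C$ or an algebraically closed field with an ultrametric absolute value. We write $\lambda(x)$ for the logarithm of the spectral radius of a matrix $x$. We are interested in what the values on $\mathcal S$ say about a representation $\rho:\pi\to \mathrm{GL}_r(K)$.

Let $X(\Sigma,r)$ be the variety of semisimple complex representations up to conjugacy. The pure mapping class group acts on it, and the unitary representations form a compact invariant subset. A basic problem is to decide whether there are other bounded orbits. See [Li] for this circle of questions.

**Some examples.** In rank two, simple curves carry all the information, as in Thurston's compactification of Teichmüller space. Biswas, Gupta, Mj and Whang [BGMW] classified the finite and the bounded orbits for $\mathrm{SL}_2(\mathbb C)$. Patel, Shankar and Whang [PSW] showed that, in positive genus, a semisimple representation into $\mathrm{SL}_2(\mathbb C)$ of finite order on simple curves has finite image. They deduced the rank two $p$-curvature conjecture for generic curves.

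For a fixed surface this fails in large rank. Koberda and Santharoubane [KS] constructed representations with infinite image in which every simple curve has finite order. On the other hand, Landesman and Litt [LL] proved that a *finite* orbit comes from a representation with finite image when $r<\sqrt{g+1}$. Simple curves are also known to determine Hitchin representations [BCL].

**Aim.** We treat arbitrary representations of any rank, in large genus. To our knowledge, the following results are new in every rank $r\geq3$.

**Theorem 1.** *For every $r$ there is an integer $g_0(r)$ with the following property. Let $g\ge g_0(r)$, let $K$ be a valued field, and let $\rho:\pi\to\mathrm{GL}_r(K)$ satisfy*
$$\sup_{s\in\mathcal S}\lambda(\rho(s))<\infty .$$
*Then all eigenvalues of all elements of $\rho(\pi)$ have absolute value $1$. If $\rho$ is semisimple, its image is bounded, and for $K=\mathbb C$ it is conjugate into $\mathrm U(r)$.*

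**Corollary 2.** *Let $g\ge g_0(r)$.*

1. *A point of $X(\Sigma,r)$ has relatively compact mapping class group orbit if and only if it is unitary.*
2. *There is a finite set $\mathcal C\subset\mathcal S$ whose characteristic polynomials define a finite morphism from $X(\Sigma,r)$ to an affine space.*
3. *Every boundary point of Parreau's compactification [Pa2] for $\mathrm{SL}_r$ over a local field is nonzero on some curve of $\mathcal C$.*

Our proof gives no value for $g_0(r)$. For curves of finite order we also obtain an explicit bound.

**Theorem 3.** *Let $\rho$ be a semisimple representation of $\pi$ of rank $r$ over an algebraically closed field, such that $\rho(s)$ has finite order for all $s\in\mathcal S$. Then $\rho(\pi)$ is finite if $g\ge g_0(r)$. Over $\mathbb C$, it is also finite if $g\ge32r^2$.*

A smooth complex curve of genus $g$ with $n$ punctures is *generic* if its moduli point lies in no proper subvariety of $\mathcal M_{g,n}$ defined over $\overline{\mathbb Q}$.

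**Corollary 4.** *On a generic curve of genus $g\ge32r^2$, an algebraic connection of rank $r$ whose $p$-curvature vanishes for almost all $p$ has finite monodromy.*

**On the structure of the proof.** We use the method of Parreau [Pa2], which extends work of Morgan–Shalen, Bestvina and Paulin. She rescales a sequence of representations by their minimal displacement and obtains a representation over an ultrametric field. Eigenvalues pass to the limit, and the limit spectrum is nonzero.

We let the genus tend to infinity at the same time. The limit then has infinitely many handles with bounded generators. An ultrametric argument allows us to treat several of these handles as if they were identical (Section 4). On a surface with identical handles, every word is the value of a simple curve (Section 3). So the limit spectrum is nonzero on a simple curve.

This proves Theorem 1 for ultrametric fields. Over $\mathbb C$ it bounds the displacement in terms of $r$ alone, and a pigeonhole argument finishes the proof (Section 5). The use of repeated handles to produce trivial ones is due, for finite groups, to Dunfield and Thurston [DT]. The explicit bound comes from a separate averaging argument and from [LL] (Section 6).

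## 2. Preliminaries

### 2.1. Displacement

Let $K$ be a valued field. Put $\iota=1$ if $K=\mathbb C$ with its usual absolute value, and $\iota=0$ otherwise. We use the operator norm associated with the Hermitian norm on $K^r$ in the first case, and with the maximum norm in the second.

For a finite symmetric set $Y\subset\mathrm{GL}_r(K)$, the *minimal displacement* is
$$\delta(Y)=\inf_{h\in \mathrm{GL}_r(K)}\ \max_{y\in Y}\ \log\|hyh^{-1}\|\ \ge0 .$$
A product $x$ of $\ell$ elements of $Y$ satisfies $\lambda(x)\le\ell\,\delta(Y)$.

**Lemma 2.1.** *Let $B$ be a bounded subset of a finite-dimensional vector space over $K$ or $\mathbb R$, and let $\eta>0$. Then $B$ contains a basis of its span in which all elements of $B$ have coordinates of absolute value at most $1+\eta$. If $B$ is finite, one can take $\eta=0$.*

*Proof.* Choose a basis in $B$ whose determinant is maximal up to a factor $1+\eta$, and apply Cramer's rule. ∎

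The next lemma is a form of the non-vanishing of the spectrum, see [Pa1].

**Lemma 2.2.** *Let $\Gamma\subset\mathrm{GL}_r(K)$ be a group with $\lambda\le0$ on $\Gamma$. If $\Gamma$ acts semisimply, it is bounded. If $K$ is ultrametric, then $\delta(Y)=0$ for every finite symmetric $Y\subset\Gamma$.*

*Proof.* If $\Gamma$ is irreducible, it contains a basis of the matrix algebra by Burnside's theorem. The traces of the elements of $\Gamma$ against this basis are bounded, so $\Gamma$ is bounded. This gives the first assertion.

Suppose $K$ is ultrametric. We may assume that the absolute value is nontrivial. Put $\Gamma$ in block triangular form with irreducible diagonal blocks. In each block, apply Lemma 2.1 to the orbit of a basis. In the resulting basis, the entries of the diagonal blocks are bounded by $1+\eta$. Rescaling the blocks makes the other entries of the elements of $Y$ smaller than $1$. ∎

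**Hermitian forms.** Let $K=\mathbb C$ and let $Q$ be a positive definite Hermitian form. Taking norms and adjoints with respect to $Q$, put
$$\delta_Q(Y)=\max_{y\in Y}\log\|y\|_Q,\qquad \Delta_Q(x)=\|x^*x-1\|_Q,\qquad \Delta_Q(Y)=\max_{y\in Y}\Delta_Q(y).$$
Then $\delta(Y)=\inf_Q\delta_Q(Y)$. For symmetric $Y$, the eigenvalues of the matrices $y^*y$ lie between $e^{-2\delta_Q(Y)}$ and $e^{2\delta_Q(Y)}$, and the upper value is attained. Hence
$$\Delta_Q(Y)=e^{2\delta_Q(Y)}-1\ \ge\ 2\delta_Q(Y).\tag{1}$$

Let $Y^\ell$ be the set of products of at most $\ell$ elements of $Y$. The following inequality is due to Breuillard and Fujiwara [BF].

**Lemma 2.3.** *For $K=\mathbb C$ we have $\delta(Y^\ell)\ge \dfrac{\sqrt\ell}{2\sqrt r}\,\delta(Y)$.*

*Proof.* The space of forms is CAT(0) for the metric in which $d(Q,Q\circ y)$ is the Hilbert–Schmidt norm of $\log y^*y$. For any finite symmetric set $Z$,
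$$2\delta_Q(Z)\le\max_{z\in Z}d(Q,zQ)\le2\sqrt r\,\delta_Q(Z).$$
Fix $Q$. Let $R_j$ and $c_j$ be the circumradius and circumcentre of $Y^jQ$. For $y\in Y\cup\{1\}$ we have $yY^jQ\subset Y^{j+1}Q$, so the CAT(0) inequality gives
$$R_{j+1}^2\ge R_j^2+d(c_{j+1},yc_j)^2 .$$
Thus $d(c_j,yc_j)^2\le4(R_{j+1}^2-R_j^2)$ for all $y\in Y$, and so $\delta(Y)^2\le R_{j+1}^2-R_j^2$. Summing over $j$ gives $\sqrt\ell\,\delta(Y)\le R_\ell\le2\sqrt r\,\delta_Q(Y^\ell)$. ∎

### 2.2. Surfaces

A *piece* is one of the following:

- a *handle*, that is, a one-holed torus, with generators $a,b$ and boundary word $[a,b]=aba^{-1}b^{-1}$;
- an annulus, with generator and boundary word $c$.

The *sum* $P_1\natural\cdots\natural P_M$ is obtained by attaching the pieces in this order along the boundary of a disc. The base point lies on that boundary. The fundamental group is free on the generators of the pieces, and the outer boundary is the product of the boundary words. Homeomorphisms of sums are always the identity on the boundary.

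A *standard system* of $\Sigma$ is an identification of $\Sigma$ minus an open disc with such a sum. We denote it by the set $\mathcal G\subset\pi$ of its generators and their inverses. We use the following standard facts (see [FM]).

**(S1)** A cyclic permutation of the pieces does not change $\mathcal G$. Given at most $N$ chosen pieces, we can therefore arrange that at least $(g-N)/N$ other handles come after all of them.

**(S2)** A subsequence of the pieces spans a subsurface $R$, and nonseparating simple curves of $R$ belong to $\mathcal S$. A homeomorphism $f$ of $R$ extends to $\Sigma$. It carries $\mathcal G$ to a standard system containing the images of the generators of $R$. If the pieces of $R$ are consecutive, the extension can be chosen to fix the generators of the other pieces.

**(S3)** Let $s$ be a nonseparating simple loop at the base point of a sum, and let $(a,b)$ be one of its handles. Then $f(a)=s^{\pm1}$ for some homeomorphism $f$. Every element of $\mathcal S$ is conjugate to an element of some standard system.

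**(S4)** Cutting each handle along $a$ or along $b$ gives a disc with holes. Its standard generators are, in order, the elements $c$ and the two factors of
$$a\cdot(ba^{-1}b^{-1})\qquad\text{or}\qquad(aba^{-1})\cdot b^{-1},$$
according to the curve that was cut. The braid moves $(y,z)\mapsto(yzy^{-1},y)$ and $(y,z)\mapsto(z,z^{-1}yz)$ give new standard generators. The product of any nonempty subsequence of standard generators is a simple loop.

**Lemma 2.4 (sliding).** *Let $R$ be a sum, $H$ a handle with generators $a,b$, and $w\in\pi_1(R)$. There is a homeomorphism $f$ of $R\natural H$ such that every homomorphism $\psi$ on $\pi_1(R\natural H)$ with $\psi(a)=1$ satisfies*
$$\psi f=\psi\ \text{ on }\pi_1(R),\qquad\psi f(a)=1,\qquad\psi f(b)=\psi(wb).$$

*Proof.* Cut along a curve homotopic to $a$ and cap off the two new boundary circles. We get $R$ with two marked discs $D_1,D_2$. The quotient of $\pi_1(R\natural H)$ by the normal closure of $a$ is $\pi_1(R)*\langle b\rangle$. Here $b$ is an arc from the base point to $D_1$ followed by an arc from $D_2$ back to the base point.

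Push $D_1$ around a loop by an isotopy of $R$ fixing $D_2$, so that the first arc is multiplied by $w$. The resulting homeomorphism acts trivially on $\pi_1(R)$. After regluing, it gives $f$, which preserves the curve along which we cut. ∎

### 2.3. Asymptotic cones of valued fields

We recall the construction of [Pa2, §3], allowing the field to vary. Let $\omega$ be a nonprincipal ultrafilter on $\mathbb N$. Let $K_k$ be valued fields, and let $\delta_k>0$ satisfy $\iota_k/\delta_k\to0$. For a sequence $x_k\in K_k$, put
$$|(x_k)|=\lim\nolimits_\omega|x_k|^{1/\delta_k}.$$
Let $K_\omega$ be the ring of sequences for which this is finite, modulo those for which it is zero. It is an ultrametric field, because $2^{\iota_k/\delta_k}\to1$.

A monic polynomial over $K_\omega$ lifts to monic polynomials whose roots are bounded at this scale. Their factorizations pass to the limit, so $K_\omega$ is algebraically closed.

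If $x_k\in\mathrm{GL}_r(K_k)$ and $\log\|x_k^{\pm1}\|=O(\delta_k)$, the limit $x$ lies in $\mathrm{GL}_r(K_\omega)$. Every element of this group is such a limit, and limits respect products. Looking at the entries and at the factorization of the characteristic polynomial, we obtain
$$\log\|x\|=\lim\nolimits_\omega\frac{\log\|x_k\|}{\delta_k},\qquad\lambda(x)=\lim\nolimits_\omega\frac{\lambda(x_k)}{\delta_k}.\tag{2}$$

## 3. Surfaces with identical handles

Let $S_0$ be a sum of pieces and let $H_i$ be handles with generators $a_i,b_i$. Let
$$\varphi:\pi_1(S_0\natural H_1\natural\cdots\natural H_m)\longrightarrow\pi_1(S_0)*F(a,b)$$
be the homomorphism which is the identity on $\pi_1(S_0)$ and sends every $a_i$ to $a$ and every $b_i$ to $b$.

The first lemma is related to Culler's observation that $[a,b]^3$ is a product of two commutators [Cu].

**Lemma 3.1.** *There is a homeomorphism $f$ of $H_1\natural\cdots\natural H_6$ with $\varphi f(a_4)=\varphi f(b_4)=1$.*

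*Proof.* Cut $H_1\natural H_2\natural H_3$ along $a_1$, $b_2$ and $a_3$. The standard generators $x_1,\dots,x_6$ of (S4) are
$$a_1,\quad b_1a_1^{-1}b_1^{-1},\quad a_2b_2a_2^{-1},\quad b_2^{-1},\quad a_3,\quad b_3a_3^{-1}b_3^{-1}.$$
Move $x_6$ to the left past $x_5$, leaving $x_6$ unchanged. Then replace $(x_4,x_6)$ by $(x_4x_6x_4^{-1},x_4)$. By (S4), the element
$$\gamma=x_1\cdot x_4x_6x_4^{-1}$$
is a simple loop. Its homology class is $a_1-a_3$, so it is nonseparating. Moreover
$$\varphi(\gamma)=a\cdot b^{-1}(ba^{-1}b^{-1})b=1 .$$

By (S3), some homeomorphism of $H_1\natural H_2\natural H_3$ sends $a_1$ to $\gamma^{\pm1}$. Apply it, together with its copy on $H_4\natural H_5\natural H_6$. Composing with $\varphi$ gives a homomorphism $\psi$ with
$$\psi(a_1)=\psi(a_4)=1,\qquad\psi(b_1)=\psi(b_4).$$
Now apply Lemma 2.4 with $R=H_1\natural H_2\natural H_3$, $H=H_4$ and $w=b_1^{-1}$. ∎

**Proposition 3.2.** *Let $w_1,\dots,w_q\in\pi_1(S_0)$. There is a homeomorphism $f$ of $S_0\natural H_1\natural\cdots\natural H_{6q}$ such that*
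$$\varphi f(b_{6j-2})=w_j\qquad(1\le j\le q).$$

*Proof.* Apply Lemma 3.1 in each block of six handles. The resulting homomorphism is the identity on $\pi_1(S_0)$ and is trivial on each $H_{6j-2}$.

For each $j$ in turn, apply Lemma 2.4 to $H_{6j-2}$ and $w_j$, taking for $R$ the sum of all preceding pieces. The image of $b_{6j-2}$ becomes $w_j$, and the images of the generators of all other pieces are unchanged. ∎

## 4. The simple spectrum

### 4.1. Infinitely many handles

In this subsection, $K$ is ultrametric and its absolute value is nontrivial.

**Lemma 4.1.** *Let $(v_i)_{i\ge1}$ be a bounded sequence in $K^N$, and let $P$ be an $m$-linear form. Suppose that $|P(v_{i_1},\dots,v_{i_m})|\le M$ whenever $i_1<\dots<i_m$. Then*
$$\inf_n|P(v_n,\dots,v_n)|\le M .$$

*Proof.* Fix $0<\eta\le1$ and $t\in K$ with $0<|t|\le1$. Let $e_1,\dots,e_N$ be the standard basis, and put
$$E_n=\{v_i:i\ge n\}\cup\{te_1,\dots,te_N\}.$$
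Let $V_n$ be the supremum of the absolute values of the determinants of $N$ vectors of $E_n$. The sequence $V_n$ is nonincreasing, with limit $V\ge|t|^N>0$. Fix $n$ with $V_n<(1+\eta)V$.

For every $n'\ge n$, the set $E_{n'}$ contains a basis whose determinant exceeds $V/(1+\eta)$ in absolute value. By Cramer's rule, the coordinates of $v_n$ in this basis are bounded by $(1+\eta)^2$. Thus $v_n=u+e$, where $\|e\|\le4|t|$ and $u$ is a finite combination of vectors $v_i$, $i\ge n'$, with coefficients bounded by $(1+\eta)^2$.

Do this $m$ times, each time taking $n'$ larger than all indices already used. We obtain $u_1,\dots,u_m$, and the expansion of $P(u_1,\dots,u_m)$ involves only increasing tuples of indices. The ultrametric inequality gives
$$|P(v_n,\dots,v_n)|\le\max\big((1+\eta)^{2m}M,\ C|t|\big),$$
where $C$ depends only on $P$ and $\sup_i\|v_i\|$. Let $\eta$ and $t$ tend to $0$. ∎

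**Proposition 4.2.** *Let $S_0$ be a sum of pieces and let*
$$\rho:\pi_1(S_0)*F(a_1,b_1,a_2,b_2,\dots)\to\mathrm{GL}_r(K)$$
*be a representation for which the matrices $\rho(a_i^{\pm1}),\rho(b_i^{\pm1})$ form a bounded set. Suppose that $\lambda(\rho(s))\le\Lambda$ for every nonseparating simple loop $s$ of every sum $S_0\natural H_{i_1}\natural\cdots\natural H_{i_6}$ with $i_1<\dots<i_6$. Then $\lambda(\rho(w))\le\Lambda$ for all $w\in\pi_1(S_0)$.*

*Proof.* By Proposition 3.2 there is a nonseparating simple loop $W$ in $S_0\natural H_1\natural\cdots\natural H_6$ with $\varphi(W)=w$. Write $W(i_1,\dots,i_6)$ for the word obtained by replacing the six handles with $H_{i_1},\dots,H_{i_6}$. For increasing indices it is a nonseparating simple loop, while $W(i,\dots,i)=w$ for every $i$.

Put $\sigma_j(x)=\operatorname{tr}\bigwedge^jx$. Since $K$ is ultrametric,
$$\lambda(x)=\max_{1\le j\le r}\tfrac1j\log|\sigma_j(x)|.\tag{3}$$

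Let $v_i$ be the vector of all monomials of degree at most $r|W|$ in the entries of $\rho(a_i^{\pm1})$ and $\rho(b_i^{\pm1})$, where $|W|$ is the word length. The sequence $(v_i)$ is bounded. Treating the matrices of $S_0$ as constants, we obtain $6$-linear forms $P_j$ such that, for all indices,
$$\sigma_j\big(\rho(W(i_1,\dots,i_6))\big)=P_j(v_{i_1},\dots,v_{i_6}).$$
By (3), this is bounded by $e^{j\Lambda}$ for increasing indices. For equal indices it equals $\sigma_j(\rho(w))$. Lemma 4.1 gives $|\sigma_j(\rho(w))|\le e^{j\Lambda}$, and we conclude by (3). ∎

### 4.2. Comparison with the displacement

For a standard system $\mathcal G$, let $\mathcal C(\mathcal G)$ be the finite set of elements of $\mathcal S$ of word length at most $g$. When $\rho$ is understood, we write $\delta(\mathcal G)$ for $\delta(\rho(\mathcal G))$, and similarly for other subsets of $\pi$.

**Theorem 4.3.** *For every $r$ there are $g_1$ and $C\geq1$ such that, if $g\ge g_1$, then for every valued field $K$, every $\rho:\pi\to\mathrm{GL}_r(K)$ and every standard system $\mathcal G$,*
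$$\delta(\mathcal G)\le\frac12\max_{s\in\mathcal C(\mathcal G)}\lambda(\rho(s))+C\iota .$$

*Proof.* Otherwise there are counterexamples $(\Sigma_k,K_k,\rho_k,\mathcal G_k)$ with $g_1=C=k$. Let $\delta_k=\delta(\mathcal G_k)$ and let $\Lambda_k$ be the corresponding maximum. Since $\mathcal C(\mathcal G_k)$ is nonempty and symmetric, $\Lambda_k\ge0$. Hence
$$\delta_k>0,\qquad\Lambda_k<2\delta_k,\qquad\iota_k/\delta_k\to0 .$$
After conjugating, we may assume that $\log\|\rho_k(s)\|\le2\delta_k$ for all $s\in\mathcal G_k$.

By Lemma 2.1, we can choose at most $r^2$ elements of $\mathcal G_k$ such that every matrix of $\rho_k(\mathcal G_k)$ is a combination of their images with coefficients bounded by $1$. Take the pieces containing these elements. By (S1), we may assume that they are followed by a number of handles tending to infinity. After passing to a subsequence, the chosen pieces form a fixed sum $S_0$. Let $Y$ consist of its generators and their inverses. For every $h\in\mathrm{GL}_r(K_k)$ we have
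$$\delta_k\le\max_{y\in Y}\log\|h\rho_k(y)h^{-1}\|+\iota_k\log r^2.\tag{4}$$

Form the field $K_\omega$ at the scales $\delta_k$. The limits of the generators of $S_0$ and of the following handles define a representation
$$\rho_\omega:\pi_1(S_0)*F(a_1,b_1,a_2,b_2,\dots)\to\mathrm{GL}_r(K_\omega),$$
in which all generators and their inverses have norm at most $e^2$.

Every element of $\mathrm{GL}_r(K_\omega)$ lifts, so (2) and (4) give $\delta(\rho_\omega(Y))\ge1$. In particular the absolute value of $K_\omega$ is nontrivial. By Lemma 2.2, some $w\in\pi_1(S_0)$ has $\lambda(\rho_\omega(w))>0$. Replacing $w$ by a power, we may assume that $\lambda(\rho_\omega(w))>2$.

Let $s$ be a nonseparating simple loop of $S_0\natural H_{i_1}\natural\cdots\natural H_{i_6}$, with increasing indices. For large $k$ it belongs to $\mathcal C(\mathcal G_k)$, by (S2). Thus (2) gives $\lambda(\rho_\omega(s))\le2$. Proposition 4.2 now gives $\lambda(\rho_\omega(w))\le2$, a contradiction. ∎

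## 5. The boundedness theorem

### 5.1. A uniform bound

Let $\rho$ satisfy the hypothesis of Theorem 1, with $g\ge g_1$. Put
$$\Lambda=\sup_{s\in\mathcal S}\lambda(\rho(s)),\qquad\delta^*=\sup_{\mathcal G}\delta(\mathcal G),$$
where $\mathcal G$ runs over all standard systems. By (S3) we have $\Lambda\le\delta^*$. By Theorem 4.3 we have $\delta^*\le\Lambda/2+C\iota$. Since $\Lambda$ is finite, it follows that
$$\delta^*\le2C\iota.\tag{5}$$

It suffices to prove that $\delta^*=0$. Indeed, then $\lambda\le0$ on $\rho(\pi)$, so all eigenvalues have absolute value $1$, and Lemma 2.2 gives the remaining assertions.

For ultrametric $K$, this is (5).

### 5.2. The complex case

Put $\delta_0=2C$ and suppose that $0<\delta^*\le\delta_0$. We show that $g$ is bounded in terms of $r$. All constants below depend only on $r$, and we identify elements of $\pi$ with their matrices.

By (1), there is $\kappa\ge2$ such that every finite symmetric set $Z$ satisfies
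$$\Delta_Q(Z)\le\kappa\,\delta_Q(Z)\qquad\text{whenever }\delta_Q(Z)\le2\delta_0.\tag{6}$$

**Reduction to boundedly many pieces.** Choose $\mathcal G$ with $\delta(\mathcal G)\ge\delta^*/2$. For a matrix $x$, let $T_x$ be the real linear operator $Q\mapsto Q\circ x-Q$ on Hermitian forms, and put $v(x)=(x,T_x)$. These vectors lie in a real vector space of dimension $N=2r^2+r^4$. Note that, for fixed positive definite $Q$,
$$\Delta_Q(x)=\sup_{u\ne0}\frac{|T_x(Q)(u)|}{Q(u)}$$
is a seminorm evaluated on $T_x$.

By Lemma 2.1 there are at most $N$ elements $y_i\in\mathcal G$ such that
$$v(s)=\sum_it_i(s)\,v(y_i),\qquad|t_i(s)|\le1\qquad(s\in\mathcal G).\tag{7}$$
Let $S_0$ be the sum of the pieces containing the $y_i$, positioned as in (S1). Let $Y$ consist of its generators and their inverses.

For every $Q$, formula (7) gives $\Delta_Q(\mathcal G)\le N\Delta_Q(Y)$. Take forms $Q$ for which $\delta_Q(Y)$ tends to $\delta(Y)\le\delta_0$. By (1) and (6),
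$$\delta^*\le2\delta(\mathcal G)\le N\kappa\,\delta(Y).$$
By Lemma 2.3, there is therefore $\ell=\ell(r)$ such that
$$\delta(Y^\ell)>2\kappa\delta^*.\tag{8}$$

**Almost identical handles.** Apply Proposition 3.2 to the list $w_1,\dots,w_q$ of all words of length at most $\ell$ in $Y$. There are finitely many possibilities for $S_0$. So we may assume that $q$, and the word lengths of the images of the generators under $f^{\pm1}$, are bounded by a constant $L=L(r)$.

Let $\varepsilon>0$, to be chosen in terms of $r$. Attach to each handle the coefficients in (7) of its four letters $a^{\pm1},b^{\pm1}$. If $g$ is large in terms of $r$ and $\varepsilon$, the pigeonhole principle gives $6q$ handles after $S_0$ whose coefficients differ pairwise by at most $\varepsilon$. Call them $H_1,\dots,H_{6q}$, in order, and let $R=S_0\natural H_1\natural\cdots\natural H_{6q}$.

By (S2), $f$ carries $\mathcal G$ to a standard system $f\mathcal G$. Choose $Q$ with $\delta_Q(f\mathcal G)\le2\delta^*$. Every generator of $R$ is a word of length at most $L$ in $f\mathcal G$. By (1), there is a constant $C_1$ such that the generators of $R$ and their inverses satisfy
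$$\|x\|_Q\le C_1,\qquad\Delta_Q(x)\le C_1\delta^*.\tag{9}$$
These bounds apply in particular to the $y_i$. So if $x,x'$ are corresponding letters of two of the chosen handles, (7) gives
$$\|x-x'\|_Q\le NC_1\varepsilon,\qquad\|x^*x-x'^*x'\|_Q\le NC_1\varepsilon\,\delta^*.\tag{10}$$

**End of the proof of Theorem 1.** Write $W=f(b_{6j-2})=x_1\cdots x_p$, with $p\le L$. Replacing each letter of a handle $H_i$ by the corresponding letter of $H_1$ turns $W$ into $w_j$, by Proposition 3.2. We have the identity
$$W^*W-1=\sum_{i=1}^pz_i^*(x_i^*x_i-1)z_i,\qquad z_i=x_{i+1}\cdots x_p .$$
Compare it term by term with the same identity for $w_j$. By (9) and (10), there is a constant $C_2$, independent of $\varepsilon$, such that
$$\Delta_Q(w_j)\le\Delta_Q(W)+C_2\varepsilon\,\delta^*.$$

Take $\varepsilon=1/C_2$. Since $W\in f\mathcal G$, inequality (6) gives $\Delta_Q(W)\le2\kappa\delta^*$. Hence
$$2\delta(Y^\ell)\le\Delta_Q(Y^\ell)\le(2\kappa+1)\delta^*,$$
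which contradicts (8). Thus $\delta^*=0$ once $g$ exceeds a bound $g_0(r)\ge g_1$. ∎

### 5.3. Proof of Corollary 2

1. The mapping class group is transitive on nonseparating simple curves. A relatively compact orbit therefore bounds their characteristic polynomials, and Theorem 1 applies. Conversely, the unitary representations form a compact invariant set.

2. Fix $\mathcal G$ and take $\mathcal C=\mathcal C(\mathcal G)$. By Theorem 4.3, a bound on the characteristic polynomials of $\mathcal C$ bounds $\delta(\mathcal G)$. The representation is then conjugate into a fixed compact subset of $\mathrm{Hom}(\pi,\mathrm{GL}_r(\mathbb C))$. So the morphism is proper. Being a morphism of affine varieties, it is finite.

3. By [Pa2], a boundary point is the nonzero spectrum of a representation into $\mathrm{SL}_r$ over an ultrametric field. If this spectrum vanished on $\mathcal C$, Theorem 4.3 over an algebraic closure would give $\delta(\mathcal G)=0$. The whole spectrum would then vanish. ∎

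## 6. Representations of finite order on simple curves

### 6.1. Arbitrary characteristic

We prove the first assertion of Theorem 3. The matrix entries of $\rho$ lie in a finitely generated field $k_0$. Apply Theorem 1 to every ultrametric absolute value on $\overline{k_0}$ and, in characteristic zero, to every embedding of $\overline{k_0}$ into $\mathbb C$.

Each eigenvalue of each element has absolute value $1$ in all these cases. It is therefore algebraic over the prime field, and it is a root of unity (by Kronecker's theorem in characteristic zero). Only finitely many roots of unity have degree at most $r$ over $k_0$. So each irreducible constituent of $\rho$ has finitely many traces. By Burnside's theorem, as in Lemma 2.2, its image is finite. ∎

### 6.2. The span of simple loops

**Proposition 6.1.** *Let $\sigma$ be a complex representation of $\pi$, and let $A$ be the span of $\sigma(\pi)$, of dimension $N$. If $g\ge16N$, then $A$ is spanned by $1$ and $\sigma(\mathcal S)$.*

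*Proof.* Choose a basis of $A$ in $\sigma(\pi)$. The structure constants, and the coordinates of the generators and their inverses, lie in a finitely generated ring. Reducing modulo a maximal ideal, it suffices to treat an algebra $A$ of dimension $N$ over a finite field, spanned by the image of $\sigma:\pi\to A^\times$.

Fix a standard system $P_1\natural\cdots\natural P_M$ with the $g$ handles first. The orbit of $\sigma$ under the homeomorphisms of this sum is finite. Let $\tau$ be a uniformly random element of it.

An *increasing product* is a product $s_1s_2\cdots$ with $s_i\in\{1,a_i,b_i^{-1}\}$ for a handle and $s_i\in\{1,c_i\}$ for an annulus. By (S4), it is a nonseparating simple loop as soon as it contains a letter of a handle.

Let $U_k$ be the span of the images under $\tau$ of the increasing products in the first $k$ handles. Let $B_k$ be the algebra generated by the images of these handles. Let $Z_k$ denote either of the two subgroups
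$$\{x\in A^\times:U_kx=U_k\}\qquad\text{or}\qquad B_k^\times .$$
Both are unchanged when $\tau$ is composed with a homeomorphism of $P_{k+1}\natural\cdots\natural P_M$. Let $F_k$ be the event that $\tau$ sends some generator of these later pieces outside $Z_k$. We claim that, for $k\le g-3$,
$$\mathbb P(F_k)\le4\,\mathbb P\big(\tau(a_{k+1})\notin Z_k\big).\tag{11}$$

Let $s$ be an increasing product in the later pieces, with independent uniformly chosen factors. Fix $\tau\in F_k$, and consider the last piece having a letter $x$ with $\tau(x)\notin Z_k$. The factors after this piece are sent into $Z_k$. Given the factors before it, the choices $1$ and $x$ cannot both give $\tau(s)\in Z_k$. So $\tau(s)\notin Z_k$ with probability at least $1/3$.

The probability that $s$ contains no letter of a handle is at most $1/27$, and $1/3-1/27>1/4$. For each fixed $s$ containing such a letter, (S3) and the invariance of the law of $\tau$ give
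$$\mathbb P(\tau(s)\notin Z_k)=\mathbb P(\tau(a_{k+1})\notin Z_k).$$
Averaging over $s$ proves (11).

If $\tau(a_{k+1})\notin Z_k$, then the dimension of $U_k$, respectively $B_k$, increases at the next step. This can happen at most $N-1$ times. Put $h=8N$. By (11), for each of the two choices of $Z_k$ there is $k<h$ with $\mathbb P(F_k)<1/2$.

For $Z_k=B_k^\times$, this shows that the first $h$ handles generate $A$ with probability greater than $1/2$. The same then holds for any $h$ consecutive handles, since a homeomorphism braiding two blocks of handles carries the generators of the first $h$ to theirs.

Now take the index $k<h$ obtained for the stabilizer of $U_k$. Since $k+h\le g$, there is a $\tau$ for which the later pieces both stabilize $U_k$ and generate $A$. Then $U_k$ is a right ideal containing $1$, so $U_k=A$. By construction, $U_k$ is spanned by $1$ and elements of $\sigma(\mathcal S)$. ∎

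**Corollary 6.2.** *If $g\ge32r^2$, two points of $X(\Sigma,r)$ with the same traces on $\mathcal S$ are equal.*

*Proof.* Apply Proposition 6.1 to $\rho\oplus\rho'$, for which $N\le2r^2$. The difference of the two traces is a linear form on $A$ that vanishes on $1$ and on the image of $\mathcal S$. So it vanishes identically. ∎

**End of the proof of Theorem 3.** We use the theorem of Landesman and Litt [LL]: *a complex representation of $\pi$ of rank $r<\sqrt{g+1}$, whose conjugacy class has a finite orbit under the pure mapping class group, has finite image.*

As in §6.1, the eigenvalues of the $\rho(s)$, $s\in\mathcal S$, lie in a finite set of roots of unity. So the trace function of each $s\in\mathcal S$ takes finitely many values on the orbit of $\rho$. It is therefore constant on each irreducible component of the Zariski closure of that orbit. By Corollary 6.2, each component is a point. The orbit is finite, and the theorem of Landesman and Litt applies. ∎

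### 6.3. The $p$-curvature conjecture

*Proof of Corollary 4.* We use three known results on a connection whose $p$-curvature vanishes for almost all $p$.

- It has regular singularities (Katz [Ka]). Its differential Galois group is therefore the Zariski closure of its monodromy.
- On a generic curve, its monodromy along every simple closed curve has finite order (Shankar [Sh]; see also [PSW]).
- If the identity component of its differential Galois group is solvable, its monodromy is finite (André [An] and Bost [Bo], extending work of D. and G. Chudnovsky).

By the second result and Theorem 3, the semisimplification of the monodromy has finite image. By the first, the identity component of the differential Galois group is then unipotent. The third result finishes the proof. ∎

## References

[An] Y. André, *Sur la conjecture des $p$-courbures de Grothendieck–Katz et un problème de Dwork*, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.

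[BCL] M. Bridgeman, R. Canary, F. Labourie, *Simple length rigidity for Hitchin representations*, Adv. Math. 360 (2020).

[BF] E. Breuillard, K. Fujiwara, *On the joint spectral radius for isometries of non-positively curved spaces and uniform growth*, Ann. Inst. Fourier 71 (2021).

[BGMW] I. Biswas, S. Gupta, M. Mj, J. P. Whang, *Surface group representations in $\mathrm{SL}_2(\mathbb C)$ with finite mapping class orbits*, Geom. Topol. 26 (2022).

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[Cu] M. Culler, *Using surfaces to solve equations in free groups*, Topology 20 (1981).

[DT] N. Dunfield, W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

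[KS] T. Koberda, R. Santharoubane, *Quotients of surface groups and homology of finite covers via quantum representations*, Invent. Math. 206 (2016).

[Li] D. Litt, *Motives, mapping class groups, and monodromy*, arXiv:2409.02234.

[LL] A. Landesman, D. Litt, *Canonical representations of surface groups*, Ann. of Math. 199 (2024).

[Pa1] A. Parreau, *Sous-groupes elliptiques de groupes linéaires sur un corps valué*, J. Lie Theory 13 (2003).

[Pa2] A. Parreau, *Compactification d'espaces de représentations de groupes de type fini*, Math. Z. 272 (2012).

[PSW] A. Patel, A. N. Shankar, J. P. Whang, *The rank two $p$-curvature conjecture on generic curves*, Adv. Math. 386 (2021).

[Sh] A. N. Shankar, *The $p$-curvature conjecture and monodromy around simple closed loops*, Duke Math. J. 167 (2018).
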